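\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill $\Box$ \medskip}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cala}{{\mathcal A}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\calr}{{\mathcal R}}
\newcommand{\liea}{{\mathfrak a}}
\newcommand{\lieb}{{\mathfrak b}}
\newcommand{\liec}{{\mathfrak c}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\lieh}{{\mathfrak h}}
\newcommand{\liel}{{\mathfrak l}}
\newcommand{\liep}{{\mathfrak p}}
\newcommand{\liet}{{\mathfrak t}}
\newcommand{\lieu}{{\mathfrak u}}
\newcommand{\so}{{\mathfrak{so}}}
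\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\reg}{{\rm reg}}

\title{Orthogonal implosions and Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $U$ be the unipotent radical of a parabolic subgroup $P$ of a complex reductive group $G$. When a $U$-action extends to $G$, its quotient is governed by the affine variety $\Spec \calo(G/U)$. This is the universal symplectic implosion, constructed by Guillemin, Jeffrey and Sjamaar \cite{GJS} for Borel subgroups and by Kirwan \cite{K} for all $P$. Its hyperk\"ahler counterpart \cite{DKS} is
$$Q_P = \Spec \calo(T^*(G/U)),$$
the complex symplectic quotient of $T^*G$ by the non-reductive group $U$.

It is not easy to find the functions on $Q_P$ from this definition. Dancer, Hanany and Kirwan \cite{DHK} proposed a description in which only reductive groups appear: the implosion should be the Coulomb branch of a quiver ending in a bouquet of abelian nodes. For special linear groups this was proved by Gannon and Williams \cite{GW}. The extension to their parabolic subgroups, proposed in \cite{BDGHZ}, was proved by Gannon and Webster \cite{GWe}. For the other classical groups the conjecture is due to Dancer, Hanany and Kirwan and to Bourget, Dancer, Grimminger, Hanany, Kirwan and Zhong \cite{DHK,BDGHKZ}, and it is still recorded as a conjecture in the recent paper of Crooks and Mayrand \cite{CM}. The quivers now have orthogonal and symplectic nodes. Their representations are in general not of cotangent type, so their Coulomb branches have to be defined as in \cite{BDFRT} rather than \cite{BFN}.

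This paper proves the conjecture for all orthogonal and spin groups, and extends it to every parabolic subgroup. Let $N \geq 3$, and let $P \leq SO(N)$ have Levi subgroup
$$L = GL(n_1) \times \cdots \times GL(n_s) \times SO(n_0).$$
All groups are complex, and the Langlands dual groups are $SO(2k)^\vee = SO(2k)$ and $SO(2k+1)^\vee = Sp(2k)$. Form a quiver by joining the last node of the chain
$$SO(2) - Sp(2) - SO(4) - Sp(4) - \cdots - SO(N-1)^\vee$$
to the first node of each of the legs
$$GL(n_i) - GL(n_i-1) - \cdots - GL(1), \qquad SO(n_0)^\vee - SO(n_0-1)^\vee - \cdots - SO(2).$$
The last leg is absent if $n_0 \leq 1$. Let $\Gamma^\vee$ be the product of the nodes, and let $M$ be the symplectic representation given by the edges (see $\S$4.1). When $P$ is a Borel subgroup the legs form a bouquet of $\lfloor N/2 \rfloor$ abelian nodes.

\begin{theorem} \label{main}
Let $G=SO(N)$. Then $Q_P$ is isomorphic, as an affine Poisson scheme, to the Coulomb branch of $(\Gamma^\vee, M)$. The isomorphism takes the Gelfand--Zeitlin system on $Q_P$ to the integrable system of the Coulomb branch. It takes the $\CC^*$-action {\rm (\ref{action})} below to the monopole grading.

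The same is true for $G = \Spin(N)$, with $\Gamma^\vee$ replaced by its quotient by the diagonal subgroup $\{\pm 1\}$.
\end{theorem}

In particular the monopole formula, which was used in \cite{BDGHKZ} to test the conjecture in examples, gives the Hilbert series of $Q_P$ in every rank (Corollary \ref{monopole}). The conjecture for the groups $Sp(2n)$ is not treated here.

The comparison of affine schemes outside codimension two in the base of an integrable system goes back to \cite{BFM,BFN}. Related descriptions of Coulomb branches by gluing are given by Teleman \cite{T} and by Bielawski and Foscolo \cite{BF}. Such a comparison normally starts from an explicit birational map, which in the non-cotangent case would require control of the signs in the Weyl group action. We show instead that for our representations the local models can be glued in at most one way (Theorem \ref{rigid}). We then find the same local models on $T^*(G/U)$, using the Gelfand--Zeitlin flows of Kostant and Wallach \cite{KW} and Colarusso and Evens \cite{CE}. That orthosymplectic chains should correspond to chains of orthogonal subgroups is a prediction of S-duality; see \cite{GaW}, and \cite{N}, which reports on work of Finkelberg, Hanany and Nakajima on orthosymplectic quivers.

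In $\S$2 we recall what is needed about regular centralisers and Coulomb branches. The uniqueness theorem is proved in $\S$3, and the Gelfand--Zeitlin system is studied in $\S$4. In $\S$5 we finish the proof of Theorem \ref{main}, and Example \ref{lastex} works out the case $G=SL(2)$.

\subsection{Index of notation}

\noindent $\Gamma, S, \Lambda, \liea, W, \liec, \calo_\ell, J$ \hfill $\S$2.1

\noindent $M, \calr, \cala(\Gamma^\vee,M), d_\chi, m(\lambda)$ \hfill $\S$2.2

\noindent $\delta, F, A, A_F, A_\ell, r^\lambda$ \hfill $\S$3

\noindent $X, \mu_G, \mu_L, V_m, \Phi$ \hfill $\S$4.1

\noindent $\nu$ \hfill $\S$5.2

\section{Regular centralisers and Coulomb branches}

\subsection{Regular centralisers}

Let $\Gamma$ be a connected reductive group with maximal torus $S$ and Weyl group $W$, and let $\Lambda$ be the character lattice of $S$. Put
$$\liea = \Lambda \otimes \CC = \Lie(S)^* = \Lie(S^\vee), \qquad \liec = \liea/W = \Lie(\Gamma)^*/\!/\Gamma .$$
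Unless another group is named, a {\em root} means a root $\alpha$ of $\Gamma^\vee$. It is a linear function on $\liea$, and its coroot $\alpha^\vee$ lies in $\Lambda$. If $\ell$ is a nonzero linear function on $\liea$, then $\calo_\ell$ denotes the localisation of $\calo(\liea)$ at the prime ideal $(\ell)$.

The {\em regular centraliser} $J = J_\Gamma$ is a smooth commutative affine group scheme over $\liec$ with the following properties (\cite{BFM}, \cite{Ngo} $\S$2).

\begin{itemize}
\item[(J1)] If $x \in \Lie(\Gamma)^*$ has image $c \in \liec$, there is a homomorphism from $J_c$ to the stabiliser $\Gamma_x$. It depends algebraically and equivariantly on $x$, and is an isomorphism when $x$ is regular. The Lie algebra of $J_c$ is $T^*_c\liec$, and the derivative of the homomorphism sends $df_c$ to $df_x$ for each invariant polynomial $f$.
\item[(J2)] There is a $W$-equivariant homomorphism $J \times_{\liec} \liea \to S \times \liea$, which is an isomorphism away from the root hyperplanes. For each root $\alpha$ it identifies the coordinate ring of $J$ over $\calo_\alpha$ with $\calo_\alpha[\Lambda][(e^{\alpha^\vee}-1)/\alpha]$.
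\end{itemize}

Suppose that $\Gamma$ acts on a smooth symplectic variety with moment map $\mu$. By (J1), $J$ acts on this variety over $\liec$ and preserves $\mu$. The infinitesimal action is given by the Hamiltonian vector fields of functions on $\liec$. After base change to the complement of the root hyperplanes in $\liea$ it becomes a Hamiltonian action of $S$, whose moment map is the projection to $\liea$.

\subsection{Coulomb branches}

Let $M$ be a symplectic representation of $\Gamma^\vee$. A sum over $\chi$ will run over all the weights of $M$, and a product over $\pm\chi$ will run over one weight from each opposite pair. Assume the anomaly cancellation condition: $\sum_\chi \chi(\alpha^\vee)^2 \in 4\ZZ$ for every root $\alpha$. Put
$$d_\chi(\lambda,\mu) = \tfrac12 \big(|\chi(\lambda)| + |\chi(\mu)| - |\chi(\lambda+\mu)|\big), \qquad m(\lambda) = \tfrac12 \sum_\chi |\chi(\lambda)| .$$
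We use the following results, of which the first two are from \cite{BDFRT}.

\begin{itemize}
\item[(B1)] There is a ring object $\calr$ in the $\Gamma^\vee[[t]]$-equivariant derived category of the affine Grassmannian $\Gr_{\Gamma^\vee}$, obtained by $!$-pullback from a universal object for $Sp(M)$. Its equivariant cohomology $\cala(\Gamma^\vee,M)$ is a commutative graded algebra over $H^*_{\Gamma^\vee}({\rm pt}) = \calo(\liec)$. The spectrum of this algebra is the {\em Coulomb branch}, and the map to $\liec$ is its integrable system.
\item[(B2)] The $!$-restriction of $\calr$ to the affine Grassmannian of a Levi subgroup is the ring object for that subgroup. If $M = E \oplus E^*$ is of cotangent type, then $\cala(\Gamma^\vee,M)$ is the algebra attached to $E$ in \cite{BFN}.
\item[(B3)] (\cite{BFN} $\S$4.) The algebra $\cala(S^\vee,M)$ has a basis $\{r^\lambda\}$ over $\calo(\liea)$, indexed by the points $\lambda \in \Lambda$ of $\Gr_{S^\vee}$. Up to a nonzero constant factor,
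\begin{equation} \label{product}
r^\lambda r^\mu = \prod_{\pm\chi} \chi^{d_\chi(\lambda,\mu)} \; r^{\lambda+\mu}.
\end{equation}
\item[(B4)] (\cite{BFM}, \cite{BFN} $\S$5.) We have $\cala(\Gamma^\vee,0) = \calo(J)$, and after base change to $\liea$ the class of the fixed point $\lambda$ is $e^\lambda$. If $M$ is of cotangent type there is an algebra homomorphism $\cala(\Gamma^\vee,M) \to \cala(\Gamma^\vee,0)$. After base change to $\liea$ it sends $r^\lambda$ to $e^\lambda$ times a product of weights, and it becomes an isomorphism when the nonzero weights are inverted.
\end{itemize}

In the cohomological grading $\liea^*$ has degree two. By (\ref{product}), the degree of $r^\lambda$ differs from $m(\lambda)$ by an additive function of $\lambda$. This function is $W$-invariant, so it is constant on each component of $\Gr_{\Gamma^\vee}$. Removing it gives the {\em monopole grading}, in which $r^\lambda$ has degree $m(\lambda)$.

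As in \cite{BFN}, loop rotation gives a Poisson bracket of degree $-2$. The only other properties of this bracket which we need are that, over the generic point of $\liea$,
\begin{equation} \label{bracket}
\{a,a'\} = 0 \quad \mbox{ and } \quad \{a, r^\lambda\} = a(\lambda)\, r^\lambda \qquad \mbox{for } a,a' \in \liea^*.
\end{equation}

\section{Recognising a Coulomb branch}

In this section we make the following assumption.

\begin{itemize}
\item[$(*)$] The weights of $M$ are nonzero and have multiplicity one. No weight is proportional to a root, and two weights are proportional only if they agree up to sign.
\end{itemize}

Let $\delta \in \calo(\liea)$ be the product of the roots and the weights, and let $F = \CC(\liea)$. For a commutative $\calo(\liec)$-algebra $\cala$ write
$$A = \cala \otimes_{\calo(\liec)} \calo(\liea), \qquad A_F = A \otimes_{\calo(\liea)} F, \qquad A_\ell = A \otimes_{\calo(\liea)} \calo_\ell .$$
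The group $W$ acts on $A$ through the second factor, and $\cala = A^W$.

\begin{defn} \label{type}
The algebra $\cala$ is {\em of type} $(\Gamma^\vee,M)$ if it has the following properties.
\begin{itemize}
\item[(C1)] $\cala$ is torsion-free over $\calo(\liec)$, and is the intersection of its localisations at the height one primes of $\calo(\liec)$.
\item[(C2)] $A[1/\delta]$ is given a $\Lambda$-grading for which it is isomorphic to $\calo(\liea)[1/\delta][\Lambda]$, and each $w \in W$ takes degree $\lambda$ to degree $w\lambda$.
\item[(C3)] For each weight $\chi$, the subalgebra $A_\chi$ of $A_F$ is graded. Its pieces $A_{\chi,\lambda}$ are free of rank one over $\calo_\chi$, and $A_{\chi,\lambda} A_{\chi,\mu} = \chi^{d_\chi(\lambda,\mu)} A_{\chi,\lambda+\mu}$.
\item[(C4)] For each root $\alpha$ we have $A_\alpha = B[(z-1)/\alpha]$, where $B$ is a graded subalgebra of $A_F$ isomorphic to $\calo_\alpha[\Lambda]$, and $z$ is a unit of $B$ of degree $\alpha^\vee$.
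\end{itemize}
\end{defn}

\begin{rem} \label{generators}
Since $\calo(\liea)$ is finite and free over $\calo(\liec)$, (C1) implies that $A$ is the intersection of its localisations at the height one primes of $\calo(\liea)$. In (C4) we have $A_\alpha \cong B[y]/(\alpha y - z + 1)$, so $\alpha$ is not a unit of $A_\alpha$. Hence the residue field of $\calo_\alpha$ embeds in $A_\alpha/\alpha A_\alpha$, and every homogeneous element of $A_\alpha$ lies in $B$.

As $\calo(\liea)$ is factorial, it follows that the elements of $A$ of degree $\lambda$ form a free $\calo(\liea)$-module of rank one. We write $r^\lambda$ for a generator; it is unique up to a nonzero constant. These generators satisfy (\ref{product}) up to nonzero constants, so they are invertible away from the weight hyperplanes.
\end{rem}

\begin{prop} \label{coulomb}
The algebra $\cala = \cala(\Gamma^\vee,M)$ is of type $(\Gamma^\vee,M)$. As an $\calo(\liec)$-module with the monopole grading it is isomorphic to
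$$\bigoplus_{\lambda \in \Lambda \ {\rm dominant}} \calo(\liea)^{W_\lambda},$$
where $W_\lambda$ is the stabiliser of $\lambda$, and the summand indexed by $\lambda$ starts in degree $m(\lambda) - 2\sum_{\alpha>0} \alpha(\lambda)$. In particular it is free.
\end{prop}

\begin{pf}
The algebra $A$ is the $S^\vee$-equivariant cohomology of $\calr$. Let $Z \supseteq S^\vee$ be a Levi subgroup of $\Gamma^\vee$, and let $i$ be the inclusion of $\Gr_Z$ in $\Gr_{\Gamma^\vee}$. By the localisation theorem the map
\begin{equation} \label{local}
H^*_{S^\vee}(\Gr_Z, i^!\calr) \to A
\end{equation}
becomes an isomorphism when the roots which are not roots of $Z$ are inverted. It is also multiplicative. Indeed, identify $\Gr_{\Gamma^\vee}$ with the group of polynomial based loops in a maximal compact subgroup. This is equivariant for the compact torus, it turns convolution into the Pontryagin product, and it makes $\Gr_Z$ a subgroup. By (B2) the source of (\ref{local}) is the base change of $\cala(Z,M)$ to $\liea$.

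Taking $Z = S^\vee$ and using (B3) gives (C2) and (C3), because $W$ permutes the fixed points. Next let $Z$ have roots $\pm \alpha$. By $(*)$ there is a central cocharacter of $Z$ on which no weight of $M$ vanishes. Its positive and negative eigenspaces show that $M$ is of cotangent type for $Z$. The weights are units in $\calo_\alpha$, so (B4) and (J2), applied to $Z$, give (C4).

Finally filter $\Gr_{\Gamma^\vee}$ by closed unions of $\Gamma^\vee[[t]]$-orbits. By (B3) each costalk of $\calr$ is one-dimensional. The orbit through a dominant $\lambda$ has connected stabiliser and dimension $\sum_{\alpha>0}\alpha(\lambda)$, so it contributes the free module $\calo(\liea)^{W_\lambda}$ in the stated degrees. The connecting homomorphisms vanish generically on $\liec$, by the localisation theorem. By induction their targets are free, so they vanish. This gives the description of the module, and with it (C1).
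\end{pf}

\begin{theorem} \label{rigid}
Any two algebras $\cala$ and $\cala'$ of type $(\Gamma^\vee,M)$ are isomorphic over $\calo(\liec)$, by an isomorphism which respects the $\Lambda$-gradings of $A_F$ and $A'_F$.
\end{theorem}

\begin{pf}
Call a graded $F$-algebra isomorphism $\phi: A_F \to A'_F$ {\em normalised} if it takes each $r^\lambda$ to a constant multiple of the corresponding generator $r'^\lambda$. Such isomorphisms exist. For by (C2) there is a graded isomorphism $\phi_0: A[1/\delta] \to A'[1/\delta]$. By (\ref{product}) the order $n_\ell(\lambda)$ of $\phi_0(r^\lambda)/r'^\lambda$ along a prime factor $\ell$ of $\delta$ is additive in $\lambda$, so we can multiply $\phi_0$ in degree $\lambda$ by $\prod_\ell \ell^{-n_\ell(\lambda)}$.

The normalised isomorphisms form a torsor under $S = {\rm Hom}(\Lambda,\CC^*)$, and this set is preserved by conjugation by $W$. Fix one of them, $\phi$. Let $\alpha$ be a simple root, with reflection $s$. There are constants $t_s(\lambda) \in \CC^*$ such that
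$$\phi(sf) = t_s(\lambda)\, s(\phi f)$$
for all $f$ of degree $\lambda$. Let $B,z$ and $B',z'$ be as in (C4). Then $\phi(B) = B'$, and $\phi(z) = \kappa_\alpha z'$ for a unit $\kappa_\alpha$ of $\calo_\alpha$.

Let $f$ be a unit of $B$ of degree $\lambda$. Then $sf$ is a unit of $B$ of degree $\lambda - \alpha(\lambda)\alpha^\vee$, so
$$sf = u f z^{-\alpha(\lambda)}$$
for a unit $u$ of $\calo_\alpha$. Now $s$ acts trivially on $A_\alpha/\alpha A_\alpha$, since it acts trivially on $\cala$ and on $\calo_\alpha/(\alpha)$. Also $z=1$ in this quotient. Hence $u \equiv 1$ modulo $\alpha$. In the same way $s(\phi f) = u' \phi(f) z'^{-\alpha(\lambda)}$ with $u' \equiv 1$. Comparing the two formulas gives
\begin{equation} \label{cocycle}
t_s(\lambda) \equiv \kappa_\alpha^{-\alpha(\lambda)} \pmod{\alpha}.
\end{equation}
Taking $\lambda = \alpha^\vee$ shows that the residue of $\kappa_\alpha$ has constant square, and so is itself constant.

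The simple coroots are linearly independent and $\CC^*$ is divisible. We can therefore change $\phi$ by an element of $S$ so that $\kappa_\alpha \equiv 1$ modulo $\alpha$ for every simple root $\alpha$. Then each $t_s$ is trivial by (\ref{cocycle}), so $\phi$ is $W$-equivariant. Moreover
$$\phi\Big(\frac{z-1}{\alpha}\Big) = \kappa_\alpha \frac{z'-1}{\alpha} + \frac{\kappa_\alpha - 1}{\alpha},$$
so $\phi(A_\alpha) = A'_\alpha$ for the simple roots, and by equivariance for all roots. At every other height one prime the localisations are spanned by the $r^\lambda$ and the $r'^\lambda$, so they correspond too. By Remark \ref{generators} we get $\phi(A) = A'$, and taking $W$-invariants finishes the proof.
\end{pf}

\section{The Gelfand--Zeitlin system on an implosion}

\subsection{The quiver and the flows}

Let $G = SO(N)$, and let $P = LU$ be as in $\S$1. Using an invariant form to identify reductive Lie algebras with their duals, we have
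$$X = T^*(G/U) = G \times_U \liep .$$
The group $G$ acts on the left, and $l \in L$ acts by $[g,\xi] \mapsto [gl^{-1}, \Ad(l)\xi]$. The moment maps are $\mu_G[g,\xi] = \Ad(g)\xi$ and $\mu_L[g,\xi] = -\xi_\liel$, where $\xi_\liel$ is the Levi component of $\xi$.

Consider the chains of upper left corners
$$SO(2) \subset \cdots \subset SO(N), \qquad GL(1) \subset \cdots \subset GL(n_i), \qquad SO(2) \subset \cdots \subset SO(n_0),$$
the first in $G$ and the others in $L$. We choose $L$ and these chains to be stable under the conjugation $\sigma$ of $G$ with respect to its compact real form. A {\em step} is a pair $H \subset H'$ of consecutive groups in a chain. The {\em nodes} are $L$ and the smaller groups $H$ of the steps. Let $\Gamma$ be the product of the nodes; its dual is the group $\Gamma^\vee$ of $\S$1.

Let $V_m$ be the standard representation of $SO(m)^\vee$, of dimension $2\lfloor m/2 \rfloor$. We regard $V_N$ as a representation of the Levi subgroup $L^\vee$ of $SO(N)^\vee$. Then $M$ is the direct sum, over all the steps, of
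$$V_m \otimes V_{m+1} \ \mbox{ for } SO(m) \subset SO(m+1), \qquad T^*{\rm Hom}(\CC^j,\CC^{j+1}) \ \mbox{ for } GL(j) \subset GL(j+1).$$
Write $a_i$ and $b_k$ for the standard coordinates on the Cartan subalgebras of $H$ and $H'$. The weights belonging to the step are $\pm a_i \pm b_k$ in the orthogonal case and $\pm(a_i - b_k)$ in the linear case. Thus $(*)$ holds, and every weight is primitive in ${\rm Hom}(\Lambda,\ZZ)$. Anomaly cancellation holds because each $V_m$ has even dimension.

Applying the invariant polynomials of each node to its moment map gives the {\em Gelfand--Zeitlin system}
$$\Phi: X \to \liec .$$
If $r$ is the rank of $G$, then
$$\dim \liec = \tfrac12(\dim G - r) + r + \tfrac12 (\dim L - r) = \tfrac12 \dim X .$$

By $\S$2.1 the regular centraliser of each node acts on $X$. These actions preserve $\Phi$ and commute. This is clear for nodes which commute with each other. If $H_1 \subset H_2$ are nested nodes, it holds because the action of $J_{H_2}$ is $H_2$-equivariant and fixes both moment maps. So $J = J_\Gamma$ acts on $X$ over $\liec$.

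\begin{rem} \label{spin}
When $G = \Spin(N)$, replace each node by its inverse image, which is a connected double cover. Let $\Gamma$ be the product of these covers with their kernels identified. Its dual is the quotient of the previous $\Gamma^\vee$ by the diagonal $\{\pm 1\}$, which acts trivially on $M$. The new $J$ is a double cover of the old one and acts on the new $X$, and its kernel is the group of the double cover $T^*(\Spin(N)/U) \to T^*(SO(N)/U)$. The arguments which follow therefore apply to both forms of $G$.
\end{rem}

\subsection{A single step}

Let $H \subset H'$ be a step for $SO(N)$. Write $\bar{x} \in \lieh$ for the corner of $x \in \lieh'$, and $\liec_H$ for $\lieh/\!/H$. The invariants of $\bar{x}$ and $x$ define a map
$$q: \lieh' \to \liec_H \times \liec_{H'},$$
and it is classical that $q$ is the invariant-theoretic quotient of $\lieh'$ by $H$ (see \cite{Knop}). Call a point of its target {\em resonant} if a weight belonging to the step vanishes there. Statements like the next lemma are familiar from \cite{KW,CE}.

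\begin{lemma} \label{step}
{\rm (i)} A non-resonant fibre of $q$ is a single free $H$-orbit. If $x$ lies in it then $x$ and $\bar{x}$ are regular.

\noindent {\rm (ii)} A resonant fibre contains a point fixed by a nontrivial torus of $H$.

\noindent {\rm (iii)} If $y \in \lieh$ is regular, the set of $x$ with $\bar{x} = y$ in any one fibre of $q$ has dimension at most the rank of $H$.
\end{lemma}

\begin{pf}
(i) Let $x$ lie on the closed orbit in the fibre. Its stabiliser is reductive, so if it is nontrivial it contains a semisimple element $h \neq 1$. The image $E$ of $h-1$ lies in the standard representation of $H$ and is preserved by $x$. In the linear case $x$ and $\bar{x}$ therefore share an eigenvalue. In the orthogonal case $E$ is nondegenerate, and it has even dimension because $\det h = 1$. So $x|_E$ is an orthogonal summand of both $x$ and $\bar{x}$, and some $a_i$ equals some $\pm b_k$. In both cases the fibre would be resonant.

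Hence the closed orbit is free, and it is the whole fibre. By Luna's slice theorem \cite{Luna}, $q$ is smooth along it. Kostant's differential criterion then shows that $x$ and $\bar{x}$ are regular.

(ii) Take $x = x_0 \oplus x_1$, where $x_0$ lies in the corner and carries the coinciding coordinate. It is a block of size one in the linear case and of size two in the orthogonal case; in the latter we choose its sign to match whichever of $\lieh$ and $\lieh'$ consists of matrices of even size. Choose $x_1$ so that it and its corner have the remaining coordinates, which is possible because the map $q$ for the smaller pair is surjective. The torus $GL(1)$ or $SO(2)$ of the first block fixes $x$.

(iii) In the orthogonal case let $v \in \CC^m$ be the column which borders $y$ in $x$. Then
$$\det(t-x) = \det(t-y)\,\big(t + v^{\rm T}(t-y)^{-1}v\big),$$
so the quadratic forms $v^{\rm T} y^i v$ are constant on our set. Its dimension is therefore at most that of their common zero set. If $v$ is a common zero, the vectors $y^iv$ span an isotropic $y$-stable subspace. Such a subspace extends to a $y$-stable maximal isotropic flag, and $y$ lies in only finitely many Borel subalgebras. So there are finitely many such subspaces, each of dimension at most $\lfloor m/2 \rfloor$.

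In the linear case $y \in {\mathfrak{gl}}(j)$ is bordered by a column $v$, a row $w$ and a diagonal entry, and this entry and the numbers $wy^iv$ are fixed. The common zero set of the $wy^iv$ is the union of the $j$-dimensional spaces $E \times E^\perp$, where $E$ runs over the finitely many $y$-stable subspaces.
\end{pf}

\subsection{The fibres of $\Phi$}

Let $X^\reg$ be the open subset of $X$ where $\mu_G$ is regular. We recall the following consequence of the Grothendieck--Springer resolution.

\begin{lemma} \label{springer}
The complement of $X^\reg$ has codimension at least two. The image of $X^\reg$ under $(\mu_G,-\mu_L)$ is $\lieg^\reg \times_{\liec_G} \liel^\reg$, and the centraliser $L_y$ acts simply transitively on the fibre over $(x,y)$.
\end{lemma}

\begin{pf}
Let $\liet \subset \lieb \subseteq \liep$ be a Cartan and a Borel subalgebra. The fibres of $\lieb \to \liet$ are irreducible and contain regular elements, and the general fibre consists of them. So the irregular elements have codimension at least two in $\lieb$. Sweeping by $P$ gives the same bound in $\liep$.

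For regular $x$, the Borel subalgebras containing $x$ correspond bijectively to the points of $\liet$ with the same invariants as $x$. Suppose that two conjugates of $\liep$ contain $x$ and give the same point of $\liec_L$. Inside them we can choose Borel subalgebras which contain $x$ and give the same point of $\liet$, so the two conjugates coincide. Thus $G \times_P \liep \to \lieg \times_{\liec_G} \liec_L$ is bijective over $\lieg^\reg$. The Levi component of a regular element lies in only finitely many Borel subalgebras of $\liel$, so it is regular. The lemma follows, because $X \to G \times_P \liep$ is a principal $L$-bundle and the fibres of $\liel^\reg \to \liec_L$ are single orbits.
\end{pf}

\begin{prop} \label{codim}
The inverse image under $\Phi$ of a closed subset of codimension at least two has codimension at least two.
\end{prop}

\begin{pf}
Let $\Omega \subseteq X^\reg$ be the open set where the moment maps of all the nodes are regular. By Lemma \ref{springer} the maps from $X^\reg$ to $\lieg$ and $\liel$ are dominant with equidimensional fibres. Taking a corner is a linear surjection, and the irregular elements of a reductive Lie algebra have codimension at least three. So the complement of $\Omega$ in $X$ has codimension at least two.

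Now build up $\mu_G$ and $\mu_L$ one corner at a time. By Lemmas \ref{step}(iii) and \ref{springer}, the dimension of each fibre of $\Phi|_\Omega$ is at most the sum of the ranks of the nodes. This sum is $\dim \liec = \dim X - \dim \liec$.
\end{pf}

Let $\liec^\circ \subseteq \liec$ be the complement of the image of the weight hyperplanes.

\begin{prop} \label{torsor}
Over $\liec^\circ$ the map $\Phi$ is a $J$-torsor.
\end{prop}

\begin{pf}
Fix $c \in \liec^\circ$. It determines the invariants of $\mu_G$ as well, since they are those of $-\mu_L$. Let $H \subset H'$ be a step, and let $y \in \lieh$ be regular with the invariants given by $c$. By Lemma \ref{step}(i), the elements of $\lieh'$ with corner $y$ and the prescribed invariants are regular, and they form a single free orbit of $H_y$.

Each chain starts with a torus. By induction along the chains, the regular centralisers of the nodes other than $L$ act simply transitively on the nonempty set of pairs in $\lieg \times \liel$ with the prescribed invariants. By Lemma \ref{springer}, $J_c$ acts simply transitively on the nonempty fibre $\Phi^{-1}(c)$.

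In particular the Hamiltonian vector fields of the coordinates on $\liec$ are independent there, so $\Phi$ is smooth over $\liec^\circ$. Over $\liec^\circ$ the map $J \times_\liec X \to X \times_\liec X$ is thus a bijective morphism of smooth varieties of the same pure dimension, and so is an isomorphism.
\end{pf}

\begin{theorem} \label{implosion}
The algebra $\cala = \calo(X)$ is of type $(\Gamma^\vee,M)$.
\end{theorem}

\begin{pf}
Since $\liea \to \liec$ is flat we have $A = \calo(X \times_\liec \liea)$. We check the four conditions in Definition \ref{type}, leaving (C3) until last.

(C1) The variety $X$ is irreducible and $\Phi$ is dominant, so $\cala$ is torsion-free. An element of all the localisations of height one is regular outside the inverse image of a subset of codimension at least two. By Proposition \ref{codim} it is regular on the smooth variety $X$.

(C2) By Proposition \ref{torsor} and (J2), the part of $X \times_\liec \liea$ where $\delta \neq 0$ is a $W$-equivariant $S$-torsor. It is trivial, because its base is factorial and affine. We say that $f$ has degree $\lambda$ if $f(sp) = \lambda(s) f(p)$ for $s \in S$.

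(C4) Over $\calo_\alpha$ we have a $J$-torsor. The $S$-torsor induced from it is trivial, and its coordinate ring is a subalgebra $B \cong \calo_\alpha[\Lambda]$ of $A_\alpha$. The $J$-torsor becomes trivial over an \'etale local extension of $\calo_\alpha$. By (J2), after this extension $A_\alpha$ is generated over $B$ by $(e^{\alpha^\vee} - u)/\alpha$ for a unit $u$, of which only the residue matters. That residue is the image of $e^{\alpha^\vee}$ in $A_\alpha/\alpha A_\alpha$, so by descent it lies in the residue field of $\calo_\alpha$. We may therefore take $u \in \calo_\alpha$, and faithful flatness gives (C4) with $z = e^{\alpha^\vee}/u$.

(C3) Fix a weight $\chi$. Let $\liea'$ be obtained from $\liea$ by removing the root hyperplanes, the other weight hyperplanes, and the root hyperplanes of $G$ in the coordinates of the node $L$. Then $X' = X \times_\liec \liea'$ is \'etale over $X$, so it is smooth and symplectic. It has a Hamiltonian $S$-action, whose moment map is the projection to $\liea'$.

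Let $\liel'$ be the set of $y \in \liel$ for which ${\rm ad}(y)$ is invertible on $\lieu$. For such $y$ the group $U$ acts simply transitively on $y + \lieu$, so $(g,y) \mapsto [g,y]$ gives an isomorphism
\begin{equation} \label{chart}
G \times \liel' \cong \mu_L^{-1}(\liel').
\end{equation}
Hence $X'$ is affine. The open subset where $\chi \neq 0$ is dense, because $X'$ is \'etale over the irreducible variety $X$. This subset is an $S$-torsor, so $X'$ is irreducible.

We claim that every fibre over $\{\chi = 0\}$ contains a point whose stabiliser in $S$ has positive dimension. Let $\chi$ belong to the step $H \subset H'$. By Lemma \ref{step}(ii) there is an $x \in \lieh'$ with the prescribed invariants which is fixed by a nontrivial torus $T_0 \leq H$. The elements $x$ and $\bar{x}$ are regular semisimple, and all the other steps are non-resonant. So after conjugating by $H$ we can arrange that the smaller corners of $x$ have the prescribed invariants. We can then extend $x$ to a point $p$ of the fibre, as in the proof of Proposition \ref{torsor}. Now $T_0$ lies in both $H_{\bar{x}}$ and $H'_x$. Its action on $p$ as a subgroup of $H_{\bar{x}}$ can thus be undone using the factor of $S$ which belongs to $H'$. When $H' = G$ we use the factor which belongs to $L$, by Lemma \ref{springer}. This proves the claim.

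In particular $X' \to \liea'$ is surjective. An $S$-invariant function on $X'$ lies in $\calo(\liea')[1/\chi]$ and so can have no pole, which gives $X'/\!/S = \liea'$. Let $p$ lie on the closed orbit over a general point of $\{\chi=0\}$. By the claim its stabiliser $S_p$ has positive dimension. Only finitely many subtori $S_1$ arise as identity components of stabilisers, and the moment map for $S_1$ is locally constant on the fixed set of $S_1$. As the point of the hyperplane is general, $\Lie(S_p) = \CC\chi$.

Let $n = \dim \liea$. The orbit through $p$ is isotropic of dimension $n-1$, and $\dim X' = 2n$. So $T_pX'$ is the sum of a trivial $S_p$-module and a two-dimensional symplectic one. This representation is faithful, because $S$ acts generically freely on the connected variety $X'$. Hence $S_p$ is a maximal torus of $SL(2)$. Since $\chi$ is primitive, it follows that $S_p$ is the image of the cocharacter $\chi:\CC^* \to S$, acting with weights $1$ and $-1$.

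By Luna's slice theorem, $X'$ is isomorphic, \'etale locally over $\liea'$, to
$$(S \times_{S_p} \CC^2) \times \CC^{n-1}.$$
If $u,v$ are the coordinates on $\CC^2$, then $uv$ and the coordinates on $\CC^{n-1}$ are coordinates on the quotient. The action fails to be free exactly over the divisor $uv=0$, so $uv$ is a unit multiple of $\chi$. The functions of degree $\lambda$ on this model form a free module over the invariants. With a suitable labelling of $u$ and $v$, a generator is $e^\lambda u^{\chi(\lambda)}$ if $\chi(\lambda) \geq 0$, and $e^\lambda v^{-\chi(\lambda)}$ otherwise. These generators multiply as (C3) requires, and (C3) descends by faithful flatness.
\end{pf}

\section{Implosions as Coulomb branches}

Proposition \ref{coulomb} and Theorems \ref{rigid} and \ref{implosion} give an isomorphism
\begin{equation} \label{iso}
\calo(X) \cong \cala(\Gamma^\vee,M)
\end{equation}
of $\calo(\liec)$-algebras, under which the generators $r^\lambda$ correspond up to constants. To complete the proof of Theorem \ref{main} we must compare the brackets and the gradings.

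\subsection{Poisson brackets}

Dilation of the cotangent fibres of $X$ covers dilation of $\liea$ and commutes with $S$. So each $r^\lambda$ is homogeneous for it, of some degree $d(\lambda)$. By $\S$2.1, with the appropriate sign convention for the symplectic form, the canonical bracket on $X$ satisfies (\ref{bracket}).

\begin{prop}
The isomorphism {\rm (\ref{iso})} is Poisson.
\end{prop}

\begin{pf}
Both brackets extend uniquely over the locus where $\liea \to \liec$ is \'etale. By (\ref{bracket}) their difference $D$ vanishes if either argument lies in $F$. By the Jacobi identity both brackets respect the $\Lambda$-grading. Hence
$$D(r^\lambda, r^\mu) = \beta(\lambda,\mu)\, r^\lambda r^\mu,$$
where $\beta: \Lambda \times \Lambda \to F$ is biadditive and alternating. Each bracket has degree $-2$ for a grading in which the $r^\lambda$ are homogeneous and $\liea^*$ has degree two. So $\beta(\lambda,\mu)$ is a homogeneous rational function of degree $-1$ on $\liea$, regular where $\delta \neq 0$. It is enough to show that it has no poles.

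For a weight $\chi$, choose a basis $\{\lambda_i\}$ of $\Lambda$ with all $\chi(\lambda_i) \geq 0$. Then $r^{\lambda_i} r^{\lambda_j}$ generates its graded piece of $A_\chi$. As both brackets preserve $A_\chi$, we get $\beta(\lambda_i,\lambda_j) \in \calo_\chi$.

For the roots, let $c_1,\ldots,c_n$ be coordinates on $\liec$, with Hamiltonian vector fields $\xi_i$ on $X$. By Proposition \ref{torsor} the $\xi_i$ frame the vertical tangent bundle over $\liec^\circ$. Thus $D = \sum b_{ij}\, \xi_i \wedge \xi_j$ there, with regular functions $b_{ij}$. Since $\xi_i$ multiplies $r^\lambda$ by the polynomial $dc_i(\lambda)$, it follows that $\beta(\lambda,\mu) \in A_\alpha \cap F = \calo_\alpha$ for every root $\alpha$.
\end{pf}

\subsection{Gradings and the monopole formula}

Let $\gamma$ run over the coroots of $G$ which correspond to the roots of $U$. Their sum $\nu$ is a central cocharacter of $L$. Let $\tau \in \CC^*$ act on $X$ by dilating the fibres by $\tau^2$ and applying $\nu(\tau)^{-1} \in L$; that is,
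\begin{equation} \label{action}
\tau \cdot [g,\xi] = [\,g\,\nu(\tau),\ \tau^2 \Ad(\nu(\tau))^{-1}\xi\,].
\end{equation}
Through the node $L$, each $\gamma$ is a cocharacter of $S$ and so a linear function on $\liea$.

\begin{prop}
The isomorphism {\rm (\ref{iso})} takes the grading defined by {\rm (\ref{action})} to the monopole grading.
\end{prop}

\begin{pf}
For (\ref{action}) the space $\liea^*$ has degree two, and $r^\lambda$ has degree $2d(\lambda) - \nu(\lambda)$. By (\ref{product}) we have $d(\lambda) + d(-\lambda) = m(\lambda)$. So we need to show that
\begin{equation} \label{odd}
d(\lambda) - d(-\lambda) = \nu(\lambda).
\end{equation}

Let $X_-$ and $r_-^\lambda$ be defined using the opposite parabolic $\sigma(P)$ and the same nodes. The conjugation $\sigma$ gives an antiholomorphic isomorphism from $X$ to $X_-$. The map $f \mapsto \overline{f \circ \sigma}$ preserves the degree for dilation and changes the sign of the $\Lambda$-degree. Hence $r_-^\lambda$ has degree $d(-\lambda)$ for dilation.

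By (\ref{chart}) both $X$ and $X_-$ contain $G \times \liel'$, with the same actions and moment maps. Thus $r^\lambda/r_-^\lambda$ lies in $F$, and its divisor is supported on the hyperplanes $\gamma = 0$. To find its order along one of them, use the identity
$$\begin{pmatrix} 1 & t^{-1} \\ 0 & 1 \end{pmatrix} \begin{pmatrix} t^{-1} & 0 \\ 0 & t \end{pmatrix} = \begin{pmatrix} 0 & 1 \\ -1 & t \end{pmatrix} \begin{pmatrix} 1 & 0 \\ t^{-1} & 1 \end{pmatrix}$$
in the copy of $SL(2)$ attached to $\gamma$. Let $g_t$ be the first of these matrices, and let $y_t = y_0 + {\rm diag}(t,-t)$, where $y_0$ is a general point of the corresponding wall in $\liet$. Conjugating $y_t$ by either of the two unipotent matrices gives a regular limit at $t=0$. So as $t \to 0$ the curve $p_t = (g_t,y_t)$ converges in $X^\reg$, and the curve $\gamma(t)p_t = (g_t \gamma(t)^{-1}, y_t)$ converges in $X_-$.

Translate both curves by the same general element of $G \times L$. By Lemma \ref{springer} and Proposition \ref{torsor}, their common image in $\liec$ then lifts to a curve in $\liea$ which crosses $\gamma=0$ transversally at a general point. Therefore $r^\lambda(p_t)$ and
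$$r_-^\lambda(\gamma(t)p_t) = t^{\gamma(\lambda)}\, r_-^\lambda(p_t)$$
both have finite nonzero limits. So $r^\lambda/r_-^\lambda$ is a constant multiple of $\prod_\gamma \gamma^{\gamma(\lambda)}$, and taking degrees gives (\ref{odd}).
\end{pf}

This completes the proof of Theorem \ref{main}. Combining it with Proposition \ref{coulomb} gives the following.

\begin{corollary} \label{monopole}
Let $U$ be the unipotent radical of any parabolic subgroup of $G=SO(N)$ or $\Spin(N)$. Then $\calo(T^*(G/U))$ is a free module over its Gelfand--Zeitlin subalgebra. Its Hilbert series for the action {\rm (\ref{action})} is
$$\sum_{\lambda \in \Lambda \ {\rm dominant}} \frac{t^{\,m(\lambda) - 2\sum_{\alpha>0}\alpha(\lambda)}}{\prod_i \big(1 - t^{2e_i(\lambda)}\big)},$$
where the $e_i(\lambda)$ are the degrees of the basic invariants of $W_\lambda$ on $\liea$. The equality holds coefficient by coefficient, with the value $\infty$ allowed (as happens when $P=G$).
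\end{corollary}

\begin{ex} \label{lastex}
Let $G = \Spin(3) = SL(2)$, and let $P$ be a Borel subgroup. Then $G/U = \CC^2 \setminus \{0\}$, so
$$\calo(X) = \CC[x_1,x_2,p_1,p_2].$$
There are two nodes, both one-dimensional tori, and the lattice $\Lambda$ consists of the pairs $(a,b)$ in $\ZZ^2$ or in $(\ZZ + \frac12)^2$. The weights of $M = V_2 \otimes V_3$ are $\pm\chi_1$ and $\pm\chi_2$, where $\chi_1 = a-b$ and $\chi_2 = -a-b$. They are coordinates on $\Lambda$; let $\lambda_1,\lambda_2$ be the dual basis.

By (\ref{product}) the Coulomb branch algebra is the polynomial ring on the four elements $r^{\pm\lambda_i}$, with $r^{\lambda_i} r^{-\lambda_i} = \chi_i$. Choose the coordinates on $\CC^2$ so that $\Spin(2)$ acts diagonally. Then the Gelfand--Zeitlin functions are spanned by $x_1p_1$ and $x_2p_2$. Up to constants, (\ref{iso}) sends $x_i$ to $r^{\lambda_i}$ and $p_i$ to $r^{-\lambda_i}$. All four generators have degree one, both for (\ref{action}) and for the monopole grading.
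\end{ex}

\begin{thebibliography}{99}

\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg and I. Mirkovi\'c, Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices, Compositio Math. 141 (2005).

\bibitem{BF} R. Bielawski and L. Foscolo, Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches, arXiv:2304.08125.

\bibitem{BDGHKZ} A. Bourget, A. Dancer, J. Grimminger, A. Hanany, F. Kirwan and Z. Zhong, Orthosymplectic implosions, J. High Energy Phys. (2021).

\bibitem{BDGHZ} A. Bourget, A. Dancer, J. Grimminger, A. Hanany and Z. Zhong, Partial implosions and quivers, J. High Energy Phys. (2022).

\bibitem{BDFRT} A. Braverman, G. Dhillon, M. Finkelberg, S. Raskin and R. Travkin, Coulomb branches of noncotangent type, arXiv:2201.09475.

\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, Towards a mathematical definition of Coulomb branches of 3-dimensional ${\mathcal N}=4$ gauge theories, II, Adv. Theor. Math. Phys. 22 (2018).

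\bibitem{CE} M. Colarusso and S. Evens, Eigenvalue coincidences and multiplicity free spherical pairs, arXiv:1410.3901; The complex orthogonal Gelfand--Zeitlin system, arXiv preprint (2018).

\bibitem{CM} P. Crooks and M. Mayrand, Universal hyperk\"ahler implosion and the cotangent bundle of the basic affine space, arXiv:2612.46919.

\bibitem{DHK} A. Dancer, A. Hanany and F. Kirwan, Symplectic duality and implosions, arXiv:2004.09620.

\bibitem{DKS} A. Dancer, F. Kirwan and A. Swann, Implosion for hyperk\"ahler manifolds, Compositio Math. 149 (2013).

\bibitem{GaW} D. Gaiotto and E. Witten, $S$-duality of boundary conditions in ${\mathcal N}=4$ super Yang--Mills theory, Adv. Theor. Math. Phys. 13 (2009).

\bibitem{GWe} T. Gannon and B. Webster, Functoriality of Coulomb branches, arXiv preprint (2025).

\bibitem{GW} T. Gannon and H. Williams, Differential operators on the base affine space of $SL_n$ and quantized Coulomb branches, arXiv:2312.10278.

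\bibitem{GJS} V. Guillemin, L. Jeffrey and R. Sjamaar, Symplectic implosion, Transform. Groups 7 (2002).

\bibitem{K} F. Kirwan, Symplectic implosion and non-reductive quotients, arXiv preprint (2008).

\bibitem{Knop} F. Knop, Der Zentralisator einer Liealgebra in einer einh\"ullenden Algebra, J. Reine Angew. Math. 406 (1990).

\bibitem{KW} B. Kostant and N. Wallach, Gelfand--Zeitlin theory from the perspective of classical mechanics I, in Studies in Lie theory, Progr. Math. 243, Birkh\"auser, 2006.

\bibitem{Luna} D. Luna, Slices \'etales, M\'em. Soc. Math. France 33 (1973).

\bibitem{N} H. Nakajima, S-dual of Hamiltonian $G$ spaces and relative Langlands duality, arXiv:2409.06303.

\bibitem{Ngo} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010).

\bibitem{T} C. Teleman, Coulomb branches for quaternionic representations, arXiv:2209.02088.

\end{thebibliography}

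\end{document}
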